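# The local scaling limits of unitary matrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the local scaling limits of Hermitian matrix models with unitary symmetry. The potentials may be any polynomials of bounded degree, or any convergent sequence of real analytic functions, and no scaling regime is prescribed. We prove that every non-degenerate limit is of one of three kinds: a finite matrix model, possibly with a random size taking two consecutive values; a bulk process, with the sine kernel, the Painlevé II kernel or one of their higher analogues; or an edge process, with the Airy kernel or that of an even member of the Painlevé I hierarchy. All of these occur, and we find the least degree that produces each of them. The possible limit laws of the largest eigenvalue are therefore the Tracy-Widom law, its higher order analogues and the laws of finite models. The classification extends to weights whose poles, zeros, jumps and hard edges merge in an arbitrary way. The infinite limits are then exactly the kernels of a single model Riemann-Hilbert problem.

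2020 MSC: 60B20, 42C05, 34M56, 35Q15.

## 1 Introduction

### 1.1 Background

This article determines the possible local limits of the point process

$$
\frac1{Z_N}\prod_{1\le j<k\le N}(x_j-x_k)^2\prod_{j=1}^Nd\mu(x_j).\tag{1.1}
$$

Here $\mu$ is a positive measure on $\mathbb R$ with infinite support and finite moments up to order $2N$. We always have $d\mu=w\,dx$ outside a finite set. When $w=e^{-NV}$, Eq. (1.1) is the eigenvalue distribution of the Hermitian matrix model with potential $V$. If $P_j$ are the orthonormal polynomials of $\mu$, the process is determinantal with kernel

$$
K(x,x')=\sqrt{w(x)w(x')}\,k_N(x,x'),\qquad k_N(x,x'):=\sum_{j<N}P_j(x)P_j(x').
$$

For a fixed real analytic $V$, the rescaled kernel tends to the sine kernel in the bulk and to the Airy kernel at a regular edge [23, 4, 14]. The equilibrium measure can also have singular points of three types [13, 14]; see the survey [20]. Each type has its own double scaling limits.

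At an interior quadratic zero of the density one finds a Painlevé II kernel [5, 10], and a hierarchy for higher zeros was derived in [3]. A singular edge gives an even member of the Painlevé I hierarchy [11, 9]; convergence of the kernel for every order was proved recently by Dai, Du and Lu [12]. At the birth of a cut one finds finite matrix models and their mixtures [2, 7, 22].

Singularities of the weight produce further kernels. For example, a root singularity at a soft edge leads to Painlevé XXXIV [19], and a pole in the bulk leads to Painlevé III [6].

It is natural to ask whether this catalogue is complete. The classification of singular points does not answer the question, since it concerns only the limiting equilibrium measure. Each of the theorems above assumes that the potential approaches a critical one at prescribed rates. At other rates a singular point can break up into cuts and gaps on several intermediate scales, and a new process could appear on any of them. To our knowledge this possibility has not been excluded, even for quartic potentials.

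We prove that no other process appears. For smooth weights, the bulk, edge and finite families contain all the non-degenerate limits. For singular weights, we identify all the limits by means of one Riemann-Hilbert problem (RHP). We make no assumption on the equilibrium measure.

The general results closest to ours concern different questions. Lubinsky [21] related bulk limits to de Branges spaces. Eichinger, Lukić, Simanek and Woracek [15, 16] obtained universality limits for a fixed measure from its Weyl function. Bourgade and Huang [25] characterised the sine and Airy processes by their loop equations.

### 1.2 The Riemann-Hilbert Problem and the Spectral Curve

Write $z=x+iy$, $\sigma_3=\operatorname{diag}(1,-1)$ and $\mathbf u\wedge\mathbf v=u_1v_2-u_2v_1$. Let $a_N>0$ be the leading coefficient of $P_{N-1}$ divided by that of $P_N$, and define

$$
\mathbf p:=\sqrt{a_N}\binom{P_N}{P_{N-1}},\qquad \mathbf q(z):=\int\frac{\mathbf p(t)}{z-t}\,d\mu(t).
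$$

Up to constant factors, $Y_N:=(\mathbf p,\mathbf q)$ solves the RHP of Fokas, Its and Kitaev [17]. The Christoffel-Darboux formula is

$$
\mathbf p(z)\wedge\mathbf p(t)=(z-t)k_N(z,t).\tag{1.2}
$$

Suppose that $w'=vw$ on an interval near which $v$ is analytic. Then $Y_N\exp(\frac12\sigma_3\int v)$ has a constant jump there. Hence

$$
A:=Y_N'Y_N^{-1}+\frac v2\,Y_N\sigma_3Y_N^{-1},\qquad Q:=-\det A\tag{1.3}
$$

are analytic across the interval and real on it. With $\psi:=\sqrt w\,\mathbf p$ we obtain the representation used by Tracy and Widom [24],

$$
\psi'=A\psi,\qquad K(x,x')=\frac{\psi(x)\wedge\psi(x')}{x-x'}.\tag{1.4}
$$

The function $Q$ defines the spectral curve at finite $N$. Our main estimate, proved in Sec. 3, says that after a constant conjugation $A$ is controlled by $\sqrt Q$, with constants independent of $\mu$ and $N$. It rests on the positivity of two Weyl functions. The use of normal families of Weyl functions is familiar from [15, 16], and the projector and loop equation in Sec. 3 belong to the formalism of Bergère and Eynard [1].

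In Sec. 4 this estimate gives compactness of the kernels. In Sec. 5 we show that positivity also fixes the behaviour of every limit at infinity, and hence the RHP that it solves. The singularities of the weight, including essential ones, stay in the jump of this model problem, a device that we take from Brightmore, Mezzadri and Mo [6]. Sec. 6 proves that every model problem is solvable and occurs as a limit. Sec. 7 treats smooth potentials.

## 2 Statement of Results

A locally finite measure $\mu$ with infinite support is *semiclassical of class at most $d$* if there are real polynomials $\sigma\not\equiv0$ and $\tau$, of degree at most $d$, such that

$$
d\mu=\omega\,dx,\qquad \sigma\omega'=\tau\omega\qquad\text{outside the zeros of }\sigma .
$$

Nothing is imposed at the zeros of $\sigma$. Root singularities, jumps, hard edges, atoms and poles of the potential are therefore all allowed.

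We call a sequence of ensembles (1.1), of sizes $N_n$, *admissible* if it has one of the following two forms, with $d$ fixed.

**(S)** The measures $\mu_n$ are semiclassical of class at most $d$, and the $N_n\ge1$ are arbitrary. This class is invariant under affine maps, so every centring and scaling is included.

**(A)** The measures are $e^{-N_nV_n}\mu_n$, with $N_n\to\infty$. The $V_n$ are real on $\mathbb R$, analytic in a fixed connected neighbourhood $\Omega$ of $\mathbb R$, and converge locally uniformly in $\Omega$ to a non-constant $V$. The $\mu_n$ are semiclassical of class at most $d$, and $\tau_n/N_n\to0$ when $\sigma_n$ is normalised to have norm one. The points are observed in the variable $(x-x_n)/\delta_n$, where $x_n$ is bounded and $0<\delta_n\to0$.

The sequence is *smooth* if $\sigma_n=1$. In case (S) this means that the potentials are polynomials of bounded degree. We write $K_n$ for the kernel and $\rho_n$ for the mean counting measure, both in the variable of observation.

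There are two families of limits. The first consists of the *finite kernels*. Let $\nu=M+\gamma$, where $M\ge0$ is an integer and $0<\gamma\le1$. For a semiclassical $\mu$ with finite moments up to order $2M$, put

$$
K_\mu^\nu(x,x'):=\sqrt{\omega(x)\omega(x')}\Bigl(\sum_{j<M}P_j(x)P_j(x')+\gamma P_M(x)P_M(x')\Bigr).\tag{2.1}
$$

Its correlation functions are affine in $\gamma$. It therefore describes the mixture, with weights $\gamma$ and $1-\gamma$, of the ensembles of sizes $M+1$ and $M$.

For the second family, let $\mu$ be semiclassical with $\tau/\sigma=\alpha/z+O(z^{-2})$ at infinity, and let $\theta$ be a real polynomial. We call $(\mu,\phi)$ a *model pair* in the following cases, where powers take their principal values.

- *Bulk.* $\phi=\mp i\theta$ for $\pm y>0$. The polynomial $\theta$ has odd degree and positive leading coefficient, and $\omega>0$ near $\pm\infty$.
- *Soft edge.* $\phi=-z^{1/2}\theta$, with the same conditions on $\theta$ and $\omega$.
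- *Hard edge.* $\phi=-z^{1/2}\theta$. Near $-\infty$ we have $\theta<0<\omega$, and near $+\infty$ we have $\omega=0$.

Put $\langle z\rangle:=(1+|z|^2)/|y|$. A function on $\mathbb C\setminus\mathbb R$ is *tempered* if it is bounded by a power of $\langle z\rangle$. The model problem asks for a matrix $Y=(\mathbf f,\mathbf g)$ such that

$$
\begin{aligned}
1.\quad&\mathbf f\text{ is entire, }\mathbf g\text{ is analytic in }\mathbb C\setminus\mathbb R,\text{ and }\det Y=1;\\
2.\quad&\mathbf g(z)-\int_{[-r,r]}\frac{\mathbf f(t)}{z-t}\,d\mu(t)\text{ extends analytically to }|z|<r,\text{ for all }r>0;\\
3.\quad&Z:=Yz^{\alpha\sigma_3/2}e^{-\phi\sigma_3}\text{ is tempered, and }Z(iy)=o(y^{1/2})\text{ as }y\to+\infty .
\end{aligned}\tag{2.2}
$$

The second condition says that $\mathbf g_+-\mathbf g_-=-2\pi i\,\mathbf f\mu$. We show in Sec. 3.1 that the *model kernel*

$$
K_\mu^\phi(x,x'):=\sqrt{\omega(x)\omega(x')}\,\frac{\mathbf f(x)\wedge\mathbf f(x')}{x-x'}\tag{2.3}
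$$

does not depend on the choice of solution.

Our main result is the following.

**Theorem 2.1.** *For every admissible sequence there are a subsequence and a finite set $S$ for which one of the following holds.*

*(a) $\rho_n(I)\to\infty$ for some bounded interval $I$.*

*(b) $\rho_n(I)\to0$ for every compact $I\subset\mathbb R\setminus S$.*

*(c) $K_n(x,x')\to\epsilon(x)\epsilon(x')K(x,x')$ locally uniformly on $(\mathbb R\setminus S)^2$. Here $\epsilon=\pm1$ is locally constant, and $K$ is a finite kernel, a model kernel, or the image of a model kernel under $x\mapsto-x$.*

*If the sequence is smooth, then in case (c) we may take $S=\emptyset$. A model kernel then has $d\mu=dx$, and a finite kernel has $d\mu=e^{-U}dx$ with $U$ a polynomial.*

The converse also holds.

**Theorem 2.2.** *The RHP (2.2) is solvable for every model pair. Every finite kernel and every model kernel describes, outside a finite set, the limit in distribution of a sequence of type (S).*

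**Remark 2.1.** Cases (a) and (b) are degenerate. The variance of the number of points in $I$ is at most $\rho_n(I)$, so in case (a) this number diverges in probability and there is no limit process. In case (b) any limit lives on $S$. In case (c) the signs do not affect the correlation functions, and the processes converge in distribution on $\mathbb R\setminus S$. We make no claim about points that collapse onto $S$.

**Remark 2.2.** The usual local parametrices satisfy (2.2) once their lens contours are folded back onto $\mathbb R$ and they are normalised to have its jump. For $d\mu=dx$, the bulk kernels with $\deg\theta=1$ and $3$ are thus the sine kernel and the Painlevé II kernel of [5, 10]. The soft edge kernels are the Airy kernel if $\deg\theta=1$, and the $\mathrm P_{\mathrm I}^{2k}$ kernels of [9, 11, 12] if $\deg\theta=2k+1$. These identifications hold up to affine maps and are not used in the proofs.

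For polynomial potentials the list can be made exact in each degree.

**Corollary 2.1.** *Let $d$ be even. Consider all ensembles, of all sizes, with $d\mu=e^{-V}dx$ and $V$ a real polynomial of degree at most $d$. Their limits in distribution, other than those carried by a fixed finite set, are exactly the determinantal processes with the following kernels:*

1. *the bulk and soft edge kernels with $d\mu=dx$ and $\deg\theta\le d-1$, and their mirror images;*
2. *the finite kernels with $d\mu=e^{-U}dx$, where $\deg U\le d$ if $\nu$ is an integer and $\deg U\le d-2$ otherwise.*

We also obtain an analogue of the extremal types theorem for independent variables.

**Corollary 2.2.** *Suppose that the largest point of a smooth admissible sequence converges in distribution, and that the limit law is not carried by a finite set. Then it is the law of the largest point of a soft edge process with $d\mu=dx$, or of a finite process with $d\mu=e^{-U}dx$ and $\nu\ge1$.*

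The first alternative gives the Tracy-Widom law and its higher order analogues [9].

## 3 Estimates at Finite $N$

All constants in this section are independent of $\mu$ and $N$.

### 3.1 Tempered Functions

**Lemma 3.1.** *(i) Let $F$ be analytic in a closed disc $D$ with real centre and radius $r$. If $|F|\le B|y|^{-k}$ on $\partial D$, then $|F|\le C_kBr^{-k}$ on the concentric disc $\frac12D$.*

*(ii) Let $F$ be analytic in a punctured neighbourhood of a real point, with $F=O(|y|^{-k})$. Then $F$ has at most a pole of order $k$ there. A tempered function that is analytic outside a finite set is rational.*

*Proof.* Take the centre at $0$. On $\partial D$ we have $|z^2-r^2|=2r|y|$, so (i) follows from the maximum principle for $(z^2-r^2)^kF$. For (ii), apply (i) in discs whose radii are comparable to the distance from the singular point, or to $|z|$ near infinity. ∎

We shall also use the following standard facts [18, Sec. 3.1]. Suppose that $F$ is analytic above and below a real interval, with $|F|\le B|y|^{-k}$. Then its boundary values $F_\pm$ exist as distributions, and their values on a test function $\eta$ are bounded by $C_\eta B$. They converge if $F$ converges off $\mathbb R$ with $B$ and $k$ fixed. If the jump $F_+-F_-$ vanishes, then $F$ extends analytically across the interval.

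Let $Y$ and $\hat Y$ solve (2.2). The entries of $\hat YY^{-1}$ have the form $\pm(\hat f_jg_k-\hat g_jf_k)$, and they are entire by the second condition. By the third they are tempered, and are $o(y)$ on the positive imaginary axis. Hence $\hat YY^{-1}$ is a constant matrix of determinant one, and the kernel (2.3) is well defined.

### 3.2 Positivity

Define the Weyl functions $m:=p_1/p_2$ and $\tilde m:=q_1/q_2$.

**Lemma 3.2.** *We have $\mathbf p\wedge\mathbf q=1$, and $\operatorname{Im}m>0>\operatorname{Im}\tilde m$ for $y>0$.*

*Proof.* Eq. (1.2) gives $\mathbf p\wedge\mathbf q=\int k_N(z,t)\,d\mu(t)=1$ and $\mathbf p\wedge\bar{\mathbf p}=2iy\,k_N(z,\bar z)$.

Let $e_z(t)=1/(z-t)$, and let $\mathcal P$ be the projection with kernel $k_N$ in $L^2(\mu)$. Since $t-s=2iy-(z-t)+(\bar z-s)$,

$$
\mathbf q\wedge\bar{\mathbf q}=\iint\frac{(t-s)k_N(t,s)}{(z-t)(\bar z-s)}\,d\mu(t)d\mu(s)=-2iy\bigl(\|e_z\|^2-\|\mathcal Pe_z\|^2\bigr).
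$$

The bracket is positive because $\mu$ has infinite support. Finally, $\mathbf u\wedge\bar{\mathbf u}=2i\operatorname{Im}(u_1\bar u_2)$. ∎

Multiplying $\mathbf p$ and $\mathbf q$ by a constant matrix in $SL_2(\mathbb R)$ preserves $K$, $Q$, Eq. (1.2) and Lemma 3.2. **From now on we use this freedom to impose $m(i)=i$.**

Let $\Pi$ be the projector onto $\mathbf p$ along $\mathbf q$:

$$
\Pi\mathbf u=(\mathbf u\wedge\mathbf q)\,\mathbf p,\qquad \Pi=\frac1{m-\tilde m}\begin{pmatrix}m&-m\tilde m\\1&-\tilde m\end{pmatrix}.\tag{3.1}
$$

**Lemma 3.3.** *For $y\neq0$,*

$$
\sqrt{1+|m|^2}\le\langle z\rangle,\qquad\|\Pi\|\le\langle z\rangle,\qquad|m'|+|\tilde m'|\le\frac{|m-\tilde m|}{|y|}.\tag{3.2}
$$

*Moreover,*

$$
\int\frac{|\mathbf p(t)|^2}{1+t^2}\,d\mu(t)\le2.\tag{3.3}
$$

*Proof.* By symmetry take $y>0$. The number $\langle z\rangle$ is twice the hyperbolic cosine of the hyperbolic distance from $z$ to $i$. The Schwarz-Pick lemma gives $\langle m\rangle\le\langle z\rangle$, which implies the first bound. It also gives $y|m'|\le\operatorname{Im}m$ and $y|\tilde m'|\le-\operatorname{Im}\tilde m$, which imply the third.

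Let $\chi(a,b)=|a-b|(1+|a|^2)^{-1/2}(1+|b|^2)^{-1/2}$ be the chordal metric. Then $\|\Pi\|=|\mathbf p||\mathbf q|=1/\chi(m,\tilde m)$. Since $\tilde m$ is closer to $\bar m$ than to $m$,

$$
2/\langle m\rangle=\chi(m,\bar m)\le2\chi(m,\tilde m).
$$

This proves the second bound.

The functions $p_2q_2=1/(m-\tilde m)$ and $p_1q_1=1/(\tilde m^{-1}-m^{-1})$ have negative imaginary parts. The jump of $p_jq_j$ is $-2\pi i\,p_j^2\mu$. By the Herglotz representation, the left-hand side of (3.3) is at most $-\operatorname{Im}(p_1q_1+p_2q_2)(i)\le\|\Pi(i)\|\le2$. ∎

### 3.3 The Lax Matrix

Let $d\rho=k_N(t,t)\,d\mu$ be the mean counting measure, and define

$$
W(z):=\int\frac{d\rho(t)}{z-t},\qquad\lambda:=W+\frac v2 .
$$

Where $v$ is analytic, the jump of $\lambda$ is $-2\pi i\rho$.

**Lemma 3.4.** *Off the real axis, wherever $v$ is analytic,*

$$
A=\lambda(2\Pi-I)+[\Pi',\Pi],\tag{3.4}
$$

$$
|Q-\lambda^2|\le\frac1{4y^2},\tag{3.5}
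$$

$$
A_{21}m-A_{11}=\lambda-\frac{m'}{m-\tilde m},\qquad A_{21}\tilde m-A_{11}=-\lambda+\frac{\tilde m'}{m-\tilde m}.\tag{3.6}
$$

*For every test function $\eta$,*

$$
\Bigl|\sum_{p_2(t)=0}\eta(t)-\int\eta\,d\rho\Bigr|\le C_\eta.\tag{3.7}
$$

*Proof.* Differentiate (1.2) in $z$ and use $\int\partial_zk_N(z,t)\,d\mu(t)=0$. This gives

$$
\mathbf p'\wedge\mathbf q=\int\frac{k_N(z,t)}{z-t}\,d\mu(t)=W(z).
$$

The second equality holds because $P_j(t)$ is orthogonal to $(P_j(z)-P_j(t))/(z-t)$. Therefore

$$
Y_N^{-1}AY_N=\begin{pmatrix}\lambda&q_2^2\tilde m'\\-p_2^2m'&-\lambda\end{pmatrix}.
$$

In this basis $\Pi=\operatorname{diag}(1,0)$. Since $\Pi'=[A,\Pi]$, the off-diagonal part of $A$ is $[\Pi',\Pi]$, which proves (3.4). Taking determinants gives $Q=\lambda^2-m'\tilde m'/(m-\tilde m)^2$, so (3.5) follows from (3.2).

Writing $\mathbf p=p_2(m,1)^T$, we find

$$
W=\frac{p_2'}{p_2}+\frac{m'}{m-\tilde m}.
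$$

Combine this with $p_2q_2=1/(m-\tilde m)$ and with the second rows of $\mathbf p'=(A-v/2)\mathbf p$ and $\mathbf q'=(A+v/2)\mathbf q$. The result is (3.6). The same formula shows that $|p_2'/p_2-W|\le1/|y|$, and taking jumps gives (3.7). ∎

Eqs. (3.2), (3.4) and (3.5), with Cauchy's estimate for $\Pi'$, give

$$
\|A(z)\|\le C\langle z\rangle\bigl(|Q(z)|^{1/2}+|y|^{-1}\bigr).\tag{3.8}
$$

**Lemma 3.5.** *Let $D$ be a closed disc with real centre in which $v$ is analytic, and suppose that $d\mu=w\,dx$ and $w'=vw$ near $D\cap\mathbb R$. Let $\Lambda\ge1$ and $|Q|\le\Lambda^2$ on $D$.*

*(i) We have $\|A\|\le C\Lambda$ on $\frac12D$.*

*(ii) If also $Q\ge\varepsilon\Lambda^2$ on $D\cap\mathbb R$, with $\varepsilon>0$, then $\rho(\frac14D\cap\mathbb R)\le C/\Lambda$.*

*The constants depend only on $D$ and $\varepsilon$.*

*Proof.* Part (i) follows from (3.8) and Lemma 3.1.

For (ii), note that $A^2=QI$, so $\psi''=(QI+A')\psi$. On $\frac13D$ we have $\|A'\|\le C\Lambda$. Hence, for large $\Lambda$,

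$$
(|\psi|^2)''\ge2\psi\cdot\psi''\ge\varepsilon\Lambda^2|\psi|^2\qquad\text{on }\tfrac13D\cap\mathbb R.
$$

Integrating against a smooth cut-off and using (3.3) gives $\int_{\frac14D\cap\mathbb R}|\psi|^2dx\le C\Lambda^{-2}$. For bounded $\Lambda$ this follows directly from (3.3). The density of $\rho$ is $A\psi\wedge\psi\le C\Lambda|\psi|^2$, which proves (ii). ∎

## 4 Compactness

We now consider an admissible sequence, and pass to subsequences without changing notation. Under a change of variable $x=x_0+\delta\xi$, the functions $\lambda$ and $Q$ become $\delta\lambda(x_0+\delta\xi)$ and $\delta^2Q(x_0+\delta\xi)$. The normalisation $m_n(i)=i$ is imposed in the variable of observation.

### 4.1 Convergence of the Spectral Curves

**Lemma 4.1.** *Along a subsequence there are a finite set $S\subset\mathbb C$, a real rational function $Q$ and numbers $\Lambda_n$ such that $Q_n/\Lambda_n^2\to Q$ locally uniformly outside $S$. Either $\Lambda_n=1$, or $\Lambda_n\to\infty$ and $Q\not\equiv0$. The singular points of the measures accumulate only at $S\cup\{\infty\}$. For a smooth sequence $S=\emptyset$.*

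*Proof.* We have $|W|\le N/|y|$, so (3.5) shows that $\sigma_n^2Q_n$ is locally $O(y^{-2})$. By Lemma 3.1, $\sigma_n^4Q_n$ is analytic at the zeros of $\sigma_n$.

In case (S), $\sigma_n^4Q_n$ is entire and tempered, and is $O(y^{4d})$ on the imaginary axis. It is therefore a polynomial of degree at most $4d$.

In case (A), work first in the original variable. We may assume that $x_n\to x_*$ and $\sigma_n\to\sigma\not\equiv0$. We may also assume that the mean counting measure divided by $N_n$ converges vaguely, to a measure with Cauchy transform $W_\infty$. By (3.5) and Lemma 3.1, the functions $\sigma_n^4Q_n/N_n^2$ are locally bounded in $\Omega$. They converge to an analytic function that equals $\sigma^4(W_\infty-V'/2)^2$ off $\mathbb R$.

This limit is not identically zero. Otherwise $W_\infty$ would have no jump, so that $W_\infty=0$ and $V'=0$. By Hurwitz's theorem, near $x_*$ we can write $\sigma_n^4Q_n/N_n^2$ as a real polynomial of fixed degree times a function converging to one without zeros.

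In both cases, therefore, in the variable of observation,

$$
Q_n=c_n\frac{\pi_n}{\sigma_n^4}\bigl(1+o(1)\bigr)
$$

locally uniformly. Here $c_n\ge0$, and $\pi_n$ and the rescaled $\sigma_n$ are real polynomials of bounded degree and norm one. Let these polynomials converge, and let $S$ be the zero set of $\lim\sigma_n$. Take $\Lambda_n=1$ if $c_n$ converges and $\Lambda_n=\sqrt{c_n}$ if $c_n\to\infty$. ∎

### 4.2 Unbounded Curves

Suppose that $\Lambda_n\to\infty$. By (3.5), a subsequence of $\lambda_n/\Lambda_n$ converges off $\mathbb R\cup S$ to a square root of $Q$. Taking jumps, we obtain

$$
\rho_n/\Lambda_n\longrightarrow\pi^{-1}\sqrt{\max(-Q,0)}\,dx\qquad\text{on }\mathbb R\setminus S.\tag{4.1}
$$

If $Q<0$ somewhere on $\mathbb R$, case (a) of Theorem 2.1 holds. Otherwise $Q>0$ on $\mathbb R$ outside a finite set. After enlarging $S$, Lemma 3.5(ii) then gives case (b).

### 4.3 Bounded Curves

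Suppose that $\Lambda_n=1$. By (3.8) and Lemma 3.5(i), we may assume that $A_n\to A$ locally uniformly outside $S$. By (3.8) and Lemma 3.1, $A$ is rational. We may also assume that $m_n$, $\Pi_n$ and $\lambda_n$ converge off $\mathbb R$ (and off $S$ in the case of $\lambda_n$), and that $\tilde m_n$ converges in the chordal metric.

By (3.3), (1.4) and Gronwall's inequality, we may assume that $\psi_n\to\psi$ in $C^1_{\rm loc}(\mathbb R\setminus S)$. Thus

$$
K_n(x,x')\longrightarrow\frac{\psi(x)\wedge\psi(x')}{x-x'}.\tag{4.2}
$$

The bound (3.5) holds in the limit. On $\mathbb R\setminus S$ the jumps of the limits are

$$
\lambda_+-\lambda_-=-2\pi i\,\psi'\wedge\psi,\qquad(\Pi_+-\Pi_-)\mathbf u=-2\pi i\,(\mathbf u\wedge\psi)\psi.\tag{4.3}
$$

If $\psi\equiv0$ we are in case (b). If $\rho_n(I)$ is unbounded for some bounded $I$, a subsequence is in case (a). The next proposition treats the remaining possibility.

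**Proposition 4.1.** *Suppose that $\psi\not\equiv0$ and that $\rho_n(I)$ is bounded for every bounded $I$. Then $\operatorname{Im}m>0>\operatorname{Im}\tilde m$ for $y>0$, and (3.2) and (3.6) hold in the limit.*

*Furthermore, there are a semiclassical measure $\mu$, with $v:=\tau/\sigma=\alpha/z+O(z^{-2})$, and a matrix $Y=(\mathbf f,\mathbf g)$ satisfying the first two conditions in (2.2). The vector $\mathbf f$ is real on $\mathbb R$, and*

$$
\mathbf f'=\Bigl(A-\frac v2\Bigr)\mathbf f,\qquad\Pi\mathbf u=(\mathbf u\wedge\mathbf g)\mathbf f,\qquad\psi=\pm\sqrt\omega\,\mathbf f.\tag{4.4}
$$

*If $S=\emptyset$, we may take $d\mu=dx$.*

*Proof.* Since $m(i)=i$, the function $m$ maps the upper half-plane into itself. By (3.7), each bounded interval contains a bounded number of poles of $m_n$. Multiply $m_n$ by the monic polynomial that vanishes at these poles, and apply (3.2) and Lemma 3.1(i). It follows that $m$ is meromorphic in $\mathbb C$ and real on $\mathbb R$, and that along a subsequence $m_n\to m$ outside a discrete set.

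If $\tilde m$ were a constant in $\mathbb R\cup\{\infty\}$, then $\Pi$ would be meromorphic, contrary to (4.3). Hence $\operatorname{Im}\tilde m<0$, and (3.2) and (3.6) pass to the limit.

Write $m=f_1/f_2$, where $f_1$ and $f_2$ are real entire functions without common zeros. The Riccati equation for $m_n$ passes to the limit and says that $(\mathbf f'-A\mathbf f)\wedge\mathbf f=0$. Therefore $\mathbf f'=(A-v/2)\mathbf f$, where $v$ is real meromorphic with poles only in $S$. Multiplying $\mathbf f$ by the exponential of a real entire function, we make $v$ equal to the sum of its principal parts.

On each component of $\mathbb R\setminus S$ the vector $\psi$ is parallel to $\mathbf f$ and solves $\psi'=A\psi$. Hence $\psi=\pm\sqrt\omega\,\mathbf f$ there, with a fixed sign and $\omega'=v\omega$.

Define $\mathbf g$ by the second equation in (4.4), so that $\mathbf f\wedge\mathbf g=1$. As in Lemma 3.3, $f_jg_j$ has negative imaginary part for $y>0$. Where $f_j\ne0$, its jump can therefore be written as $-2\pi i\,f_j^2\mu$, with $\mu$ a positive locally finite measure. There $g_j$ has jump $-2\pi i\,f_j\mu$, and $\mathbf f\wedge\mathbf g=1$ gives the same formula for the other component. The two definitions of $\mu$ thus agree, and $\mathbf g$ has jump $-2\pi i\,\mathbf f\mu$ on the whole line.

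By (4.3), $d\mu=\omega\,dx$ outside $S$. If $S=\emptyset$, then $v=0$ and $\omega$ is a positive constant, which we absorb into $\mathbf f$. ∎

The proof of (3.3) also gives

$$
\int\frac{|\mathbf f(t)|^2}{1+t^2}\,d\mu(t)\le2.\tag{4.5}
$$

## 5 Asymptotics at Infinity

We now identify the matrix $Y$ of Proposition 4.1. Let $Q\sim\kappa z^l$ at infinity, with $l=-\infty$ if $Q\equiv0$. If $l$ is odd we arrange that $\kappa>0$, by reflecting the ensembles if necessary.

### 5.1 The Phase

If $l\le-2$, put $\phi=0$. If $l\ge-1$, choose the branch of $\sqrt Q$ near infinity in the upper half-plane for which $\lambda/\sqrt Q\to1$ along the imaginary axis. This is possible by (3.5). Let $\phi'$ be the sum of the terms with exponent greater than $-1$ in the expansion of $\sqrt Q$ at infinity. Let $\phi$ be its primitive with $\phi(0)=0$, and extend it by $\phi(\bar z)=\overline{\phi(z)}$.

**Lemma 5.1.** *Let $h:=f_2z^{\alpha/2}e^{-\phi}$. Then $h$, $1/h$ and $Z=Yz^{\alpha\sigma_3/2}e^{-\phi\sigma_3}$ are tempered.*

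*Proof.* Take $y>0$ and $|z|\ge R_0$, with $R_0$ large. We claim that $\lambda-\phi'=O(1/y)$. If $l\le-2$, this follows at once from (3.5).

If $l\ge-1$, consider the set where $y|z|^{l/2}>C_1$, with $C_1$ large. It is connected, since each of its points can be moved along a circular arc to the imaginary axis. On it $|\lambda^2/Q-1|<\frac12$, and hence $\operatorname{Re}(\lambda/\sqrt Q)>0$. By (3.5), on this set

$$
|\lambda-\sqrt Q|\le\frac1{4y^2|Q|^{1/2}}=O(1/y).\tag{5.1}
$$

Outside it, $\lambda$ and $\sqrt Q$ are both $O(1/y)$. Since $\sqrt Q-\phi'=O(1/z)$, the claim follows.

By (4.4) and (3.6),

$$
\frac{h'}h=\lambda-\phi'-\frac{m'}{m-\tilde m}+O(z^{-2})=O(1/y).\tag{5.2}
$$

Integrate from $iR_0$ to $i|z|$ and then along a circular arc to $z$. This gives $\log|h|=O(\log\langle z\rangle)$. The same bound holds for $|z|\le R_0$, because the entire function $f_2$ has only real zeros. Finally,

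$$
Z=\left(h\binom m1,\ \frac1{h(m-\tilde m)}\binom{\tilde m}1\right),\tag{5.3}
$$

which is tempered by (3.1) and (3.2). ∎

For $l\ge-1$ write $\sqrt Q\sim\kappa_0z^{l/2}$. By (5.1), $R^{-l/2}\lambda(Rz)\to\kappa_0z^{l/2}$ for $y>0$ as $R\to\infty$. Near each real $x\ne0$ these functions are uniformly $O(1/y)$. Taking jumps gives, as distributions on $\mathbb R\setminus\{0\}$,

$$
R^{-l/2}(\psi'\wedge\psi)(Rx)\longrightarrow-\frac1\pi\operatorname{Im}\bigl(\kappa_0(x+i0)^{l/2}\bigr).\tag{5.4}
$$

The left-hand side is non-negative. The derivation of (5.4) uses only (3.5) and (4.3), so it does not require the hypotheses of Proposition 4.1.

### 5.2 Reduction to a Finite Ensemble

Suppose that $l\le-2$, or that $l$ is even and $\kappa>0$. Then $\phi$ is a real polynomial. Replace $(\mathbf f,\mathbf g,\mu)$ by $(e^{-\phi}\mathbf f,e^\phi\mathbf g,e^{2\phi}\mu)$, which leaves the kernel unchanged. By Lemma 5.1, $\mathbf f$ is now a polynomial and $\mathbf g$ is tempered.

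The real rational function $m$ maps the upper half-plane into itself. After multiplying $Y$ by a matrix in $SL_2(\mathbb R)$, we may assume that

$$
m=\gamma z+\gamma_0+O(1/z),\qquad\gamma>0.
$$

Let $M=\deg f_2$, so that $\deg f_1=M+1$. By (4.5), $\mu$ has finite moments up to order $2M$. A further diagonal matrix makes $\int f_2^2\,d\mu=1$ and the leading coefficient of $f_2$ positive.

We have $\operatorname{Im}(m-\tilde m)\ge\gamma y$. Thus $f_2g_2=1/(m-\tilde m)$ is $O(1/y)$, and by the Herglotz representation it is the Cauchy transform of $f_2^2\mu$. It follows that $m-\tilde m\sim iy$ on the imaginary axis. In particular $\gamma\le1$.

Put

$$
f_0:=(\gamma z+\gamma_0)f_2-f_1,\qquad g_0:=(\gamma z+\gamma_0)g_2-g_1 .
$$

Then $\deg f_0<M$. If $M=0$, then $f_0=0$ and the kernel is (2.1).

Let $M\ge1$. On the imaginary axis $g_2=O(y^{-M-1})$ and $g_0=O(y^{-M})$. For $j=0,2$, the difference between $g_j$ and the Cauchy transform of $f_j\mu$ is entire and tempered, and it tends to zero on this axis. It therefore vanishes. The decay rates now say that $f_2$ is orthogonal to all polynomials of degree less than $M$, and $f_0$ to all those of degree less than $M-1$.

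Hence $f_2=P_M$ and $f_0=\gamma_1a_MP_{M-1}$ for a constant $\gamma_1$. Lemma 3.2, applied to $\mu$ with $N=M$, gives

$$
1=\mathbf f\wedge\mathbf g=f_2g_0-f_0g_2=\gamma_1 .
$$

By (1.2), the limit (4.2) is $K_\mu^{M+\gamma}$, up to the signs in (4.4). In the smooth case $d\mu=e^{2\phi}dx$.

### 5.3 Reduction to the Model Problem

In the remaining cases $l\ge-1$, and either $l$ is even and $\kappa<0$, or $l$ is odd and $\kappa>0$.

**Lemma 5.2.** *The pair $(\mu,\phi)$ is a model pair.*

*Proof.* Let $l$ be even. Then $\phi=-i\theta$ for $y>0$, with $\theta$ a real polynomial. By (5.4), $\theta'$ and $\omega$ are positive near both $+\infty$ and $-\infty$. This is the bulk case.

Let $l$ be odd. Then $\phi=-z^{1/2}\theta$, with $\theta$ a real polynomial. By (5.4), $(|x|^{1/2}\theta)'$ and $\omega$ are positive near $-\infty$, so $\theta<0$ there. If $\omega=0$ near $+\infty$, this is the hard edge case.

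Otherwise $\omega$ is comparable to $x^\alpha$ near $+\infty$. Suppose that $\theta<0$ there. By Lemma 5.1, $|\mathbf f|$ would grow faster than any power along the curve $x+ix^{-k}$, for each large fixed $k$. Since $A$ and $v$ are rational, (4.4) and Gronwall's inequality transfer this growth to the real axis. This contradicts (4.5). Hence $\theta>0$ near $+\infty$, and we are in the soft edge case. ∎

**Lemma 5.3.** *As $y\to+\infty$, we have $\|Z(iy)\|\le y^{1/4+o(1)}$.*

*Proof.* Let $z\to\infty$ in a sector $\varepsilon\le\arg z\le\pi-\varepsilon$. There $\lambda\sim\sqrt Q$ and $1/y=o(|Q|^{1/2})$. By (3.6) and (3.2), $A_{21}\not\equiv0$ and

$$
m=r+\kappa_1z^{j/2}\bigl(1+o(1)\bigr),\qquad\tilde m=r-\kappa_1z^{j/2}\bigl(1+o(1)\bigr).\tag{5.5}
$$

Here $r=A_{11}/A_{21}$ is real rational, and $\kappa_1z^{j/2}$ is the leading term of $\sqrt Q/A_{21}$. If $j$ is even, then so is $l$, and $\kappa_1$ is purely imaginary.

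Since $\operatorname{Im}(m-\tilde m)>0$, we have $\operatorname{Im}(\kappa_1z^{j/2})\ge0$ in the whole upper half-plane. This forces $|j|\le2$, with $\kappa_1$ real if $|j|=2$. Hence $|j|\le1$.

The inequalities $\operatorname{Im}m>0>\operatorname{Im}\tilde m$ now give $\operatorname{Im}r=O(|z|^{1/2})$ in every such sector. So $r$ has no pole at infinity, and we may replace it by the constant $r(\infty)$ in (5.5). Cauchy's estimate then gives

$$
\frac{zm'}{m-\tilde m}\longrightarrow\frac j4 .
$$

On the imaginary axis, (5.1) gives $\lambda-\phi'=i\beta/z+O(y^{-3/2})$. Here $\beta$ is real, and is zero if $l$ is odd. By (5.2), $zh'/h\to i\beta-j/4$, so $|h(iy)|=y^{-j/4+o(1)}$. Inserting this and (5.5) into (5.3) gives $\|Z(iy)\|\le y^{|j|/4+o(1)}$. ∎

By Lemmas 5.1–5.3, $Y$ solves the RHP (2.2) for a model pair. This completes the proof of Theorem 2.1.

## 6 Existence of the Limits

We now prove Theorem 2.2.

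For a finite kernel $K_\mu^{M+\gamma}$, take $M+1$ points with the measure $\mu|_{(-L,L)}+tL^{-2M}\delta_L$, and let $L\to\infty$. At most one point lies at $L$. By dominated convergence the limit is a mixture of the ensembles of sizes $M+1$ and $M$. The ratio of the second weight to the first is a positive multiple of $t$, so every $\gamma\in(0,1]$ is obtained.

For the rest of the section we fix a model pair $(\mu,\phi)$, and put $k=\deg\theta$ and $v=\tau/\sigma$. Let $E=(-\infty,0]$ in the hard edge case, and $E=\mathbb R$ otherwise.

### 6.1 The Approximating Ensembles

Define

$$
\lambda_L^0:=\begin{cases}\phi'(z)\sqrt{1-z^2/L^2}&\text{in the bulk case,}\\ \phi'(z)\sqrt{1+z/L}&\text{in the edge cases.}\end{cases}
$$

This function is analytic outside $[-L,L]$, respectively $[-L,0]$. Expand it at infinity:

$$
\lambda_L^0=-\tfrac12V_L'(z)+n(L)/z+O(z^{-2}).
$$

The real polynomial $V_L'$ has degree $k$, and its leading coefficient has the sign of that of $\theta$. Hence $e^{-V_L}\mu$ has all its moments.

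The function $n(L)=-\pi^{-1}\int\operatorname{Im}\lambda_{L,+}^0\,dx$ is continuous and tends to $+\infty$. Let $L\to\infty$ through values for which $N:=n(L)-\alpha/2$ is a positive integer. Consider the ensemble of size $N$ with measure $e^{-V_L}\mu$.

For each fixed $L$, this ensemble has $\lambda_L=\lambda_L^0+O(y^{-2})$ on the imaginary axis. By (3.5),

$$
r_L:=Q_L-(\lambda_L^0)^2=O(z^{k-2}),\qquad z\to\infty.\tag{6.1}
$$

Since $z\sigma^4r_L$ is a polynomial, the $r_L$ lie in a fixed finite-dimensional space of real rational functions.

**Lemma 6.1.** *The family $r_L$ is bounded.*

*Proof.* Suppose that $r_L\to\infty$ along a subsequence. We pass to the scale on which $r_L$ competes with $(\lambda_L^0)^2$, and obtain two different solutions of the same equilibrium problem.

*Rescaling.* By (6.1) there is a largest $R$ such that

$$
\max_{|z|=R}|r_L|=\max_{|z|=R}|\lambda_L^0|^2=:\Lambda^2/R^2 .
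$$

We have $R\to\infty$ and $\Lambda\ge C^{-1}R^{1/2}$. Along a subsequence, away from the origin,

$$
R\lambda_L^0(Rz)/\Lambda\to\hat\lambda_0,\qquad R^2r_L(Rz)/\Lambda^2\to\hat r\not\equiv0 .
$$

The function $\hat r$ is real rational, has no finite pole except possibly $0$, and is $O(z^{k-2})$. If $\hat\phi$ is the leading term of $\phi$, then $\hat\lambda_0$ is $\hat\phi'\sqrt{a-bz^2}$ or $\hat\phi'\sqrt{a+bz}$, with $a,b\ge0$ and $a+b>0$.

Put $u_0:=\operatorname{Re}\int_0^z\hat\lambda_0$. The sign conditions on $\theta$ show that $u_0$ is continuous and subharmonic, and that

$$
u_0\le0\text{ on }E,\qquad\operatorname{supp}\Delta u_0\subset\{x\in E:u_0(x)=0\}.\tag{6.2}
$$

Now observe the ensemble in the variable $x/R$, with its normalisation imposed there. Its measure is $e^{-V_L(Rx)}\mu^R$, where $\mu^R(B)=R^{-1-\alpha}\mu(RB)$. The density of $\mu^R$ has a positive limit on $E\setminus\{0\}$ and eventually vanishes near each point outside $E$. The mass that $\mu^R$ gives to a bounded set is at most a power of $\Lambda$.

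For this ensemble put $\mathbf f_L:=e^{-V_L(Rz)/2}\mathbf p$. Then

$$
\mathbf f_L'=\bigl(A-\tfrac12Rv(Rz)\bigr)\mathbf f_L,\qquad\rho=(\mathbf f_L'\wedge\mathbf f_L)\,\mu^R.\tag{6.3}
$$

*The limiting potential.* The functions $u_L:=\Lambda^{-1}\log(|\mathbf f_L|/|\mathbf f_L(i)|)$ are subharmonic in $\mathbb C$. By (6.3), (3.8) and Lemma 3.5(i), they are uniformly Lipschitz on compact subsets of $\mathbb C\setminus\{0\}$. By the maximum principle they are also bounded above near $0$.

We use the compactness theorem for subharmonic functions [18, Thm. 4.1.9]. It gives a subsequence that converges in $L^1_{\rm loc}$ to a subharmonic $u$, with $\limsup\max_Bu_L\le\max_Bu$ for every compact $B$. Away from $0$ the convergence is locally uniform. We may assume that $-\Lambda^{-1}\log|\mathbf f_L(i)|\to c\in[-\infty,\infty]$.

By (3.2), replacing $|\mathbf f_L|$ by the modulus of its second component does not change the limit $u$. Hence (3.5)–(3.7) give

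$$
\Delta u=2\pi\lim\rho/\Lambda,\qquad(2\partial_zu)^2=\hat\lambda_0^2+\hat r\quad\text{off }\mathbb R.\tag{6.4}
$$

The bound (3.3) implies that $u\le c$ on $E\setminus\{0\}$. In particular $c>-\infty$. If $u(x_0)<c$, then $\mathbf f_L$ is exponentially small in $\Lambda$ on a complex neighbourhood of $x_0$. By (6.3) and (6.4), $u$ is then harmonic near $x_0$.

It follows that $\Delta u$ has no atom at $0$, since an atom would give $u(0)=-\infty$. So $\partial_zu(iy)=o(1/y)$ as $y\to0$. By (6.4), $\partial_zu=O(|z|^{-1/2})$ near $0$, and $u$ is continuous. We have shown that

$$
u\le c\text{ on }E,\qquad\operatorname{supp}\Delta u\subset\{x\in E:u(x)=c\}.\tag{6.5}
$$

*Comparison.* By (6.4), near infinity in the upper half-plane,

$$
2\partial_zu=\pm\hat\lambda_0+i\beta/z+O(|z|^{-3/2}).
$$

The middle term occurs only in the bulk case with $b=0$, and there $\beta$ is real. Since $u$ and $u_0$ are even in $y$, one of the functions $u+u_0$ and $u-u_0$ is bounded on $\mathbb C$.

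A bounded subharmonic function on $\mathbb C$ is constant. If $u+u_0$ is bounded, it is therefore constant. Suppose that $u-u_0$ is bounded. If $c=\infty$, then $u$ is harmonic, so $u_0-u$ is subharmonic and hence constant.

If $c$ is finite, put $H=u-c-u_0$. By (6.2) and (6.5), $u_0$ is harmonic where $H>0$, and $u$ is harmonic where $H<0$. Thus $|H|$ is subharmonic, and $H$ is constant.

In every case (6.4) gives $\hat r\equiv0$, a contradiction. ∎

### 6.2 Solution of the Model Problem

Return to the original variable. By Lemma 6.1, along a subsequence

$$
Q_L\to Q=\phi'^2+O(z^{k-2})
$$

outside the zero set $S$ of $\sigma$. We are therefore in the setting of Sec. 4.3. The phase of $Q$ is $\pm\phi$, apart from the term $\theta(0)$ in the bulk case, which does not affect (2.2). Eq. (5.4) fixes the sign as $+$ and shows that $\psi\not\equiv0$.

It remains to identify the measure. Put $\mathbf f_L=e^{-V_L/2}\mathbf p$ and $\mathbf g_L=e^{V_L/2}\mathbf q$. These satisfy the first two conditions in (2.2) with the given $\mu$, and $\mathbf f_L'=(A_L-v/2)\mathbf f_L$.

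By (3.3) and Gronwall's inequality, $\mathbf f_L$ is locally bounded outside $S$. By the maximum principle it is locally bounded everywhere. Let $\mathbf f_L\to\mathbf f$. Then $\psi=\sqrt\omega\,\mathbf f$, so $\mathbf f\not\equiv0$, and the measures $\rho_L$ are locally bounded.

The vector $\mathbf f$ has no zeros outside $S$, by the differential equation, and none off $\mathbb R$, by Hurwitz's theorem. Since $\Pi_L$ converges, so does $\mathbf g_L$ off $\mathbb R$. On each large circle $|\mathbf g_L|=\|\Pi_L\|/|\mathbf f_L|\le C/|y|$. By Lemma 3.1(i), the second condition in (2.2) passes to the limit.

The limit $(\mathbf f,\mathbf g)$ thus has all the properties in Proposition 4.1, with the prescribed $\mu$. By Lemmas 5.1 and 5.3 it solves (2.2), and the kernels converge to $K_\mu^\phi$. This completes the proof of Theorem 2.2.

## 7 Smooth Potentials

### 7.1 Proof of Corollary 2.1

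By Theorem 2.1 and Remark 2.1, every limit under consideration has a finite or a model kernel. The polynomials $Q_n$ have degree at most $2d-2$, so $l\le2d-2$.

In the bulk case $l=2\deg\theta-2$, and in the soft edge case $l=2\deg\theta-1$. Since $\deg\theta$ is odd, it is at most $d-1$. In the finite case $l=2\deg U-2$, so $\deg U\le d$.

Suppose that $\deg U=d$. By (3.6) and Sec. 5.2, on the imaginary axis

$$
\lambda=-\frac{U'}2+\frac{P_M'}{P_M}+\frac{m'}{m-\tilde m}=-\frac{U'}2+\frac{\nu+o(1)}z .
$$

The coefficient of $1/z$ in $\sqrt Q$ is therefore $\nu$. In $\sqrt{Q_n}$ it is $N_n$. The degree of $Q_n$ does not drop in the limit, so $N_n\to\nu$ and $\nu$ is an integer.

Conversely, the potentials $V_L$ of Sec. 6.1 have degree $\deg\theta+1$, and a finite kernel with integer $\nu$ is itself an ensemble. It remains to obtain $\nu=M+\gamma$, with $0<\gamma<1$, from potentials of degree $p+2$, where $p=\deg U$.

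Adding a constant, assume that $U\ge1$. Fix $t>0$ and take $M+1$ points with the potential

$$
V_L(x)=U(x)(1-x/L)^2+s_Lx/L,\qquad e^{-s_L}=tL^{p/2-2M-1}.
$$

For $x<L/2$ we have $V_L\to U$, and $V_L\ge U/4-|x|$ when $L$ is large. For $x\ge L/2$ put $x=L+L^{1-p/2}\xi$. Then $V_L-s_L$ tends to a positive multiple of $\xi^2$ and is at least $C^{-1}\xi^2-|\xi|$.

By dominated convergence, the configurations with exactly $j$ points beyond $L/2$ contribute

$$
\bigl(C_j+o(1)\bigr)e^{-js_L}L^{2j(M+1-j)+(1-p/2)j^2}=\bigl(C_j+o(1)\bigr)t^jL^{-(1+p/2)j(j-1)}
$$

to the partition function. Here $C_j>0$ is independent of $t$. Only $j=0$ and $j=1$ survive, and they give the ensembles of sizes $M+1$ and $M$ with weight $e^{-U}$. Choosing $tC_1/C_0=(1-\gamma)/\gamma$ completes the proof. ∎

### 7.2 Proof of Corollary 2.2

Let $F$ be the limiting distribution function, and apply Lemma 4.1.

Suppose that $\Lambda_n\to\infty$. By Lemma 3.5(ii), $F$ is constant on each interval where $Q>0$. By (4.1) and the variance bound in Remark 2.1, $F$ vanishes on each interval where $Q<0$. The law would then be carried by the zeros of $Q$, which is excluded.

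Hence $\Lambda_n=1$. Since $S=\emptyset$, the kernels converge locally uniformly on $\mathbb R^2$, either to zero or to a kernel in Theorem 2.1(c). The largest point is tight, so $F(s)$ is the probability that the limit process has no point in $(s,\infty)$.

For a bulk kernel or a reflected soft edge kernel, (5.4) shows that the mean number of such points is infinite. This would give $F\equiv0$. The zero kernel, or a finite kernel with $\nu<1$, would give $F(-\infty)>0$. Only the two stated cases remain. ∎
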